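\documentclass[leqno, 11pt, a4paper]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}

\begin{document}
\title[Scalar curvature and cross sections]{Scalar curvature, Seiberg-Witten theory and cross sections of open $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct two homeomorphic smooth $4$-manifolds, simply connected and with one end, of which the first has a cylindrical-end metric of positive scalar curvature, while the second has no complete metric whose scalar curvature is non-negative outside a compact set. This removes both auxiliary conditions, quasi-cylindricity and existence of an $L^2$ harmonic form, from a theorem of Kato. We prove that any complete oriented $4$-manifold with non-negative scalar curvature near infinity is exhausted by domains bounded by graph manifolds, and we then use Seiberg-Witten theory on finite covers to produce exotic ends without such an exhaustion. We also disprove Kato's conjecture that the $L^2$ condition alone distinguishes his examples.
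\end{abstract}

\maketitle

\section{Introduction}
Can the sign of the scalar curvature of a complete metric detect the smooth structure of an open $4$-manifold? On closed $4$-manifolds it can, by Seiberg-Witten theory. On an open manifold a positive scalar curvature $\kappa$ may decay arbitrarily fast, and the geometry of the end may degenerate arbitrarily. For this reason the known results impose some control at infinity.

Kato \cite{kato} used the following conditions. A complete manifold $(X,g)$ is {\em quasi-cylindrical-end} if it has an exhaustion $K_1 \Subset K_2 \Subset \cdots$ with diffeomorphisms $K_i \cong K_{i+1}$ that are isometric on boundary collars of a fixed width. Let $\mathcal H^+_e(X,g)$ be the space of self-dual $L^2$ harmonic $2$-forms that have an $L^2$ primitive outside a compact set. Consider
\[
(*) \qquad (X,g) \text{ is quasi-cylindrical-end}, \quad \kappa >0, \quad \mathcal H^+_e(X,g) \ne 0 .
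\]
The main theorem of \cite{kato} gives two homeomorphic open $4$-manifolds, exactly one of which has a complete metric with $(*)$.

Chodosh, Maximo and Mukherjee \cite{cmm} assumed uniform positivity instead. They found smooth structures on $\R^4$, and on the interior of any compact $4$-manifold with boundary, that carry no complete metric with $\kappa \geq 1$. Their proof starts from Gromov's exhaustion by domains whose boundaries admit positive scalar curvature \cite{gromov}. Such separating hypersurfaces are also available under a large enough quadratically decaying lower bound \cite{wz}, under sublinear volume growth \cite{bz}, or between two ends when $\kappa>0$ everywhere \cite{crz}. For a general end with $\kappa>0$ they do not exist, as $T^2 \times \R^2$ shows.

Here we keep only the sign of $\kappa$, and only near infinity:
\[
(**) \qquad \kappa \geq 0 \text{ outside a compact subset of } X .
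\]

\begin{theorem}\label{main}
There are simply connected smooth open $4$-manifolds $X$ and $X'$, each with one end, such that:

\vspace{1mm}
$(1)$ $X$ is homeomorphic to $X'$.

\vspace{1mm}
$(2)$ $X'$ has a complete metric that satisfies $(*)$ and $\kappa \geq 1$.

\vspace{1mm}
$(3)$ No complete metric on $X$ satisfies $(**)$.
\end{theorem}

We know of no earlier example in which $(**)$ distinguishes two smooth structures on an open $4$-manifold. Part $(3)$ depends only on the topology of the end, in the following sense.

\begin{theorem}\label{general}
Let $W$ be a compact connected oriented smooth $4$-manifold. Suppose that a component of $\partial W$ is a connected sum $Z_1 \sharp Z_2$ with
\[
\dim H^1(Z_1;\Z_2) \geq 2, \qquad \dim H^1(Z_2;\Z_2) \geq 1 .
\]
Then $\Int W$ is homeomorphic to a smooth manifold on which no complete metric satisfies $(**)$.
\end{theorem}

For instance, this applies to the complement of a wedge of three circles in any closed oriented smooth $4$-manifold.

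The analytic part of the proof is a structure theorem for arbitrary ends. We call a closed oriented $3$-manifold a {\em graph manifold} if each prime summand of each component can be cut along disjoint tori into Seifert fibered pieces.

\begin{theorem}\label{exhaust}
Let $(X,g)$ be a connected oriented complete non-compact Riemannian $4$-manifold with $(**)$. Then every compact subset of $X$ lies in the interior of a compact smooth domain whose boundary is a graph manifold.
\end{theorem}

The three-dimensional counterpart is an exhaustion with spheres and tori as boundaries. It is due to Chodosh, Lai and Xu under bounded geometry \cite{clx}, to Lott under a bound on area growth \cite{lott}, and to You and Zhang for one-ended manifolds with $\kappa>0$ and finite first Betti number \cite{yz}. The last work uses level sets of Green functions and the Gauss-Bonnet theorem. Our argument is closer to Lott's, who combined $\mu$-bubbles with an area bound and pointed to graph manifolds as the natural cross sections in dimension four. The new ingredient is a weight function that supplies the area bound on every complete manifold. As a consequence, an end with hyperbolic cross section has no complete metric with $\kappa \geq 0$ (Corollary \ref{tame}). This case was left open in \cite[Section 4]{lott}.

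Kato conjectured that his theorem remains true, for the same pair, when only the third condition of $(*)$ is kept. His manifolds are homeomorphic to $\sharp^3 (S^2 \times S^2) \setminus \text{pt}$, so the next result disproves this conjecture.

\begin{theorem}\label{l2}
Let $W$ be a compact connected oriented $4$-manifold with $b^+(W)>0$ whose boundary is a rational homology sphere. Then every smooth structure $X$ on $\Int W$ has a complete metric $g$ with $\mathcal H^+_e(X,g) \ne 0$.
\end{theorem}

\begin{remark}
Our pair differs from Kato's, because we need many finite covers of the end. We do not decide whether his exotic manifold, or an exotic $\R^4$, has a complete metric with $(**)$.
\end{remark}

Let us describe the pair and check $(2)$ of Theorem \ref{main}. Let $V$ be the disc bundle over $S^2$ of Euler number $2$, and put
\[
W = V \, \natural \, V \, \natural \, V, \qquad X' = \Int W .
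\]
Then $W$ is simply connected, $b^+(W)=3$, and $\partial W = (\R P^3 \sharp \R P^3) \sharp \R P^3$. In particular Theorems \ref{general} and \ref{l2} both apply to $W$.

\begin{lemma}\label{standard}
$X'$ has a cylindrical-end metric with $(*)$ and $\kappa \geq 1$.
\end{lemma}

\begin{proof}
On $V$ take a connection metric $dr^2 + f(r)^2 \theta^2 + g_{S^2}$, where $f$ is concave, and constant near $\partial V$. Its scalar curvature is $2 - 2f''/f - O(f^2)$, which is positive when $f$ is small. Positive scalar curvature with product boundary extends over the two $1$-handles that join the copies of $V$ \cite{gajer}. Attach a half cylinder and rescale. Then $\kappa \geq 1$, and a cylindrical end is quasi-cylindrical \cite[Lemma 1.2]{kato}.

By \cite[Section 4]{aps}, the self-dual $L^2$ harmonic forms $u$ make up a space of dimension $b^+(W)$, and they decay exponentially along the cylinder. There $-\int_t^{\infty} \iota_{\partial_t} u$ is an $L^2$ primitive of $u$.
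\end{proof}

The rest of the proof goes as follows. We obtain $X$ by replacing two $2$-handles of $W$ with Casson handles. Its end has many finite covers, each modelled on a graph $\Gamma$. If the end had a cross section that is a graph manifold, then in a suitable cover some non-zero class in $H^1(\Gamma)$ would vanish on all Seifert fibers, and so would be dual to spheres and tori. On the other hand, compact parts of the cover embed in closed symplectic manifolds, one for each balanced orientation of $\Gamma$, and the resulting Chern classes span $H_1(\Gamma;\R)$. These two facts contradict the adjunction inequality.

The use of Casson handles and the adjunction inequality to bound genera in open $4$-manifolds and their covers is due to Gompf \cite{gompf2, gompf3}. The route from taut foliations to closed symplectic manifolds is that of Kronheimer and Mrowka \cite{km2}. What we add is a construction that works in all the covers at once, and the counting argument that excludes graph manifolds.

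\section{Weighted area and scalar curvature}
In this section $(X,g)$ is a connected complete non-compact Riemannian $4$-manifold, and $\Delta = \Div \nabla$. By smoothing a distance function, we fix a smooth proper function $\rho: X \to [0,\infty)$ with $|\nabla \rho| \leq 1$. Domains need not be connected.

\subsection{A weight function}

\begin{lemma}\label{weight}
There is a smooth function $w = e^{\phi}$ on $X$ with
\[
2 \Delta \phi + |\nabla \phi|^2 \leq w^{2/3}, \qquad \int_X w^{4/3} + |\nabla w| < \infty .
\]
\end{lemma}

\begin{proof}
Take $0 \ne f \in C_c^{\infty}(X)$ with $0 \leq f \leq 1$, and an exhaustion by compact connected smooth domains $D_j$ containing its support. The problem
\[
4 \Delta u_j = u_j^{7/3} - f \ \text{ on } D_j, \qquad u_j | \partial D_j = 0
\]
has the subsolution $0$ and the supersolution $1$, so it has a solution with $0 \leq u_j \leq 1$. By the maximum principle, $u_j$ is positive in $\Int D_j$ and increases with $j$. By elliptic estimates, $u_j$ converges smoothly on compact sets to a positive solution $u$ on $X$.

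For $\epsilon>0$, the function $v = (u_j+\epsilon)^{1/3} - \epsilon^{1/3}$ vanishes on $\partial D_j$ and takes values in $[0,1]$. Multiplying the equation by $v$ gives
\[
\int_{D_j} \frac{4}{3} (u_j+\epsilon)^{-2/3} |\nabla u_j|^2 + u_j^{7/3} v \ \leq \ \int_X f .
\]
Let $\epsilon \to 0$ and then $j \to \infty$. By Fatou's lemma, $u^{-1/3}|\nabla u|$ and $u^{4/3}$ are in $L^2(X)$. Put $w = u^2$. Then $w^{4/3} = u^{8/3}$ and $|\nabla w| = 2 u^{4/3} \cdot u^{-1/3} |\nabla u|$ are integrable. Finally,
\[
2 \Delta \phi + |\nabla \phi|^2 = 4 \Delta u / u \leq u^{4/3} = w^{2/3} . \qedhere
\]
\end{proof}

\subsection{Asymptotics of the weighted area}

\begin{lemma}\label{cut}
For any compact $K \subset X$ and $\delta>0$, there is a compact smooth domain $\Omega_0 \supset K$ with $\int_{\partial \Omega_0} w < \delta$.
\end{lemma}

\begin{proof}
Let $\beta: \R \to [0,1]$ be smooth, with $\beta=0$ on $(-\infty, \frac12]$, $\beta=1$ on $[1,\infty)$ and $|\beta'| \leq 3$. For small $t$ and large $R$, the function $\chi = \beta(w/t) \, \beta(2 - \rho/R)$ has compact support and equals $1$ on $K$. Moreover
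\[
\int_X w |\nabla \chi| \ \leq \ 3 \int_{\{w \leq t\}} |\nabla w| + \frac{3}{R} \int_{\{w \geq t/2\}} w .
\]
The first term tends to zero with $t$, since $w>0$ and $\nabla w \in L^1$. The last integral is finite for each $t$, since $w \in L^{4/3}$. Choosing first $t$ and then $R$, we make the sum less than $\delta$. By the coarea formula and Sard's theorem, we can take $\Omega_0 = \{\chi \geq s\}$ for some regular value $s \in (0,1)$.
\end{proof}

We now replace $\Omega_0$ by a weighted $\mu$-bubble, in the sense of \cite{gromov, cl}.

\begin{prop}\label{bubble}
Suppose $\kappa \geq 0$ outside a compact set $K$. For any $\delta>0$ there is a compact smooth domain $\Omega$ with $K \subset \Int \Omega$, whose boundary $Y$ satisfies $\int_Y w < \delta$ and
\[
\int_Y 4 |\nabla \zeta|^2 + \kappa_Y \zeta^2 \ \geq \ - \int_Y w^{2/3} \zeta^2 \qquad \text{for all } \zeta \in C^{\infty}(Y).
\]
Here $\kappa_Y$ is the scalar curvature of the induced metric.
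\end{prop}

\begin{proof}
{\bf Step 1:}
We may assume that $K$ has non-empty interior and that $\delta$ is small. Fix a compact connected smooth domain $K'$ containing the $1$-neighbourhood of $K$. For a large regular value $L$ of $\rho$, put
\[
h = \frac{2}{L - \rho} \quad \text{on } \{\rho < L\}, \qquad \text{so that} \quad 2|\nabla h| \leq h^2 .
\]
On sets of finite perimeter with $K \subset \Omega \subset \{\rho<L\}$, consider
\[
\mathcal A(\Omega) = \int_{\partial^* \Omega} w + \int_{\Omega} h w ,
\]
where $\partial^*$ is the reduced boundary. As $L \to \infty$, $h$ tends to zero uniformly on compact sets. So by Lemma \ref{cut} we can fix $L$ such that $\inf \mathcal A < \delta$, and $0< h \leq 1$ on $K'$. A minimizer $\Omega$ exists by compactness in $BV$ and Fatou's lemma.

{\bf Step 2:}
We check that $\Omega$ stays away from $\{\rho = L\}$. Put $n = \nabla \rho / |\nabla \rho|$ near this level set. Since $h$ blows up there, $\Div (wn) + hw >0$ on $\{s \leq \rho < L\}$ for all $s$ close to $L$. For almost all such $s$, the divergence theorem gives
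\[
0 \ \geq \ \mathcal A(\Omega) - \mathcal A(\Omega \cap \{\rho < s\}) \ \geq \ \int_{\Omega \cap \{\rho > s\}} \Div(wn) + hw .
\]
Hence $\Omega \cap \{\rho>s\}$ has measure zero.

{\bf Step 3:}
We check that $\Omega$ contains a neighbourhood of $K$. The constants in this step depend only on $K, K', g$ and $w$, and not on $\delta$ or $L$.

The perimeter of $\Omega$ in $K'$ is at most $C \delta$, and $\vol(\Omega \cap K') \geq \vol K$. So for small $\delta$, the relative isoperimetric inequality on $K'$ gives
\[
\vol (K' \setminus \Omega) \leq C \delta .
\]
For $x \in K$ put $m(r) = \vol (B(x,r) \setminus \Omega)$. Comparison with $\Omega \cup B(x,r)$ bounds the perimeter of $\Omega$ in $B(x,r)$ by $C(m'(r) + m(r))$, for almost all $r<1$. The isoperimetric inequality then gives $m^{3/4} \leq C(m' + m)$. So there is $r_0 \in (0,1)$ such that $m^{3/4} \leq 2C m'$ for almost all $r \leq r_0$.

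If $m(r_0/2)>0$, integration yields $m(r_0) \geq c>0$. This is impossible for small $\delta$. Thus, up to a null set, $\Omega$ contains the $r_0/2$-neighbourhood of $K$.

{\bf Step 4:}
By Steps 2 and 3, $\Omega$ minimizes $\mathcal A$ without constraint near its boundary. The first term of $\mathcal A$ is the perimeter for the smooth metric $w^{2/3}g$. So $Y = \partial \Omega$ is smooth, by the regularity theory in dimensions less than $8$ (see \cite[Part III]{maggi} and \cite[Section 3]{cl}). Along $Y$ we have
\[
\kappa - 2\Delta \phi - |\nabla \phi|^2 + h^2 - 2|\nabla h| \ \geq \ - w^{2/3} .
\]
The second variation formula, Lemma \ref{second} in the Appendix, now gives the required inequality. Also $\int_Y w \leq \mathcal A(\Omega) < \delta$.
\end{proof}

\subsection{Yamabe constants of cross sections}
The Yamabe constant of a closed connected Riemannian $3$-manifold $Y$ is
\[
\inf_{\zeta \ne 0} \ ||\zeta||_{L^6}^{-2} \int_Y 8 |\nabla \zeta|^2 + \kappa_Y \zeta^2 .
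\]
Let $v_0>0$ be a lower bound for the volumes of complete hyperbolic $3$-manifolds. We use the following consequence of Perelman's work. See \cite{anderson}, or \cite[Proposition 93.10]{kl} together with \cite{ail}.

\begin{theorem}\label{perelman}
If a closed connected oriented $3$-manifold is not a graph manifold, then every metric on it has Yamabe constant at most $-6 v_0^{2/3}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{exhaust}]
Enlarge the given compact set so that $\kappa \geq 0$ outside it, and apply Proposition \ref{bubble} with $\delta = v_0$. By H\"older's inequality,
\[
\int_Y w^{2/3} \zeta^2 \ \leq \ \Big( \int_Y w \Big)^{2/3} ||\zeta||^2_{L^6} \ \leq \ v_0^{2/3} ||\zeta||^2_{L^6} .
\]
So each component of $Y$ has Yamabe constant at least $-v_0^{2/3}$, and is a graph manifold by Theorem \ref{perelman}.
\end{proof}

\begin{corollary}\label{tame}
Let $W$ be a compact connected oriented $4$-manifold with boundary. If some smooth structure on $\Int W$ has a complete metric with $(**)$, then $\partial W$ is a graph manifold.
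\end{corollary}

\begin{proof}
Apply Theorem \ref{exhaust} to the complement of an open collar of $\partial W$. Projecting along the collar, we see that each component of $\partial W$ receives a map of non-zero degree from a graph manifold. Graph manifolds are exactly the closed oriented $3$-manifolds of zero simplicial volume, by geometrization and \cite{soma}. This property passes to the target of a map of non-zero degree.
\end{proof}

\section{Seiberg-Witten theory and Casson handles}

\subsection{Symplectic $4$-manifolds}
We collect the results that we need. Gauge theory enters through the first one, which combines Taubes' non-vanishing theorem \cite{taubes} with the adjunction inequality \cite{km1}.

\begin{theorem}\label{adj}
Let $M$ be a closed connected symplectic $4$-manifold with $b^+(M) \geq 2$. Then $c_1(M)$ vanishes on every smoothly embedded sphere or torus with trivial normal bundle.
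\end{theorem}

\begin{theorem}\label{foliation}
Let $D$ be a closed connected oriented irreducible $3$-manifold.

$(1)$ \cite[Theorem 5.5]{gabai} Let $S \subset D$ be a non-empty oriented surface that realizes the Thurston norm of its class. Suppose that its components have genus at least $2$, and that no non-empty union of them is null-homologous. Then $S$ is a union of oriented leaves of a smooth taut foliation.

$(2)$ \cite[Section 3.2]{et} Let $\ker \theta$ be a smooth oriented taut foliation on $D$. There is a closed $2$-form $\eta$ that is positive on the leaves. For any such form, $\eta + d(t \theta)$ is symplectic on $D \times [-1,1]$, and the boundary is weakly convex for suitable contact structures.
\end{theorem}

For $k \geq 1$, let $CH_k$ be the Casson handle in which every kinky handle has $k$ positive double points and no negative ones. Let $T_{k,n}$ be the compact tower formed by its first $n$ stages. By Freedman \cite{freedman}, $CH_k$ is homeomorphic to $D^2 \times \R^2$, relative to the framed attaching region.

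\begin{theorem}\label{handles}
Let $N$ be a compact symplectic $4$-manifold with weakly convex boundary, possibly disconnected.

$(1)$ \cite{weinstein, eh} This structure extends over $1$-handles, and over $2$-handles attached along Legendrian knots with framing $-1$ relative to the contact framing.

$(2)$ \cite[proof of Theorem 3.1]{gompf2} Let $\lambda \subset \partial N$ be a Legendrian knot, with a framing at most $2k-1$ relative to the contact framing. Then for every $n$, attaching $T_{k,n}$ along $\lambda$ amounts to attaching handles as in $(1)$ near $\lambda$.

$(3)$ \cite{eliashberg, etnyre} $N$ embeds symplectically in a closed symplectic $4$-manifold.
\end{theorem}

In \cite{gompf2}, $(2)$ is applied to Stein handlebodies, but the construction takes place in a neighbourhood of $\lambda$. Each positive double point raises the admissible framing by $2$, and one positive double point suffices at each later stage. See also \cite[Section 2]{gompf3}.

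\begin{theorem}\label{sum}\cite[Theorem 1.4]{gompf1}
In a closed symplectic $4$-manifold, possibly disconnected, take two disjoint connected symplectic surfaces with trivial normal bundles and equal area. Identify them by an orientation-preserving diffeomorphism, covered by any fiberwise orientation-reversing isomorphism of the normal bundles. Then the resulting fiber sum is symplectic, and the form is unchanged outside arbitrarily small neighbourhoods of the surfaces.
\end{theorem}

Here Moser's theorem has been used to isotope the diffeomorphism to an area-preserving one.

\subsection{The smooth structure}\label{structure}
Let $W$ be as in Theorem \ref{general}, with boundary component $Y_0 = Z_1 \sharp Z_2$. Put
\[
G_1 = \Z_2 \oplus \Z_2, \qquad G_2 = \Z_2 .
\]
Write $Y_0 = Z_1 \sharp S^3 \sharp Z_2$, where the two sums are taken on opposite sides of a genus $2$ Heegaard surface $\Sigma \subset S^3$. Then $Y_0 = P_1 \cup_{\Sigma} P_2$, where $P_i$ is the connected sum of $Z_i$ and a handlebody. By the assumption on $Z_i$, there is an epimorphism $\pi_1(P_i) \to G_i$ that is trivial on $\pi_1(\Sigma)$.

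We use a theorem of Myers \cite{myers}: in a compact oriented $3$-manifold with no sphere in its boundary, every knot is smoothly concordant to one whose exterior is hyperbolic, of finite volume and with the non-toral boundary totally geodesic. Let $\gamma_i' \subset P_i$ be such a knot, concordant to a small unknot. Let $J \subset S^3$ be a hyperbolic slice knot, such as $6_1$, and put $\gamma_i = \gamma_i' \sharp J$.

Then $\gamma_i$ bounds a smooth disc in the part of a collar of $Y_0$ that lies over $\Int P_i$. In particular $\gamma_i$ is null-homotopic in $P_i$. Remove tubular neighbourhoods of the two discs from $W$, and call the result $W_*$. The boundary component $Y_0$ is replaced by
\[
Y_* = Q_1 \cup_{\Sigma} Q_2,
\]
where $Q_i$ is obtained from $P_i$ by an integral surgery on $\gamma_i$. We recover $W$ from $W_*$ by attaching $2$-handles along the framed cores $\lambda_i \subset \Int Q_i$ of the surgery solid tori.

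The exterior of a connected sum of two knots consists of the two exteriors and (pair of pants)$\, \times S^1$, with the meridian as the circle factor. An integral filling turns the last piece into $T^2 \times [0,1]$. Hence $Q_i$ is the union, along a torus, of the exteriors of $\gamma_i'$ and of $J$.

The map $\pi_1(P_i \setminus \gamma_i) \to G_i$ is onto, and it is trivial on the peripheral torus. So it induces an epimorphism
\[
q_i : \pi_1(Q_i) \to G_i .
\]
This is trivial on $\Sigma$, on $\lambda_i$ and on the exterior of $J$.

\begin{definition}\label{defX}
$X_k$ is the interior of the manifold obtained from $W_*$ by attaching a copy of $CH_k$ along each of the framed knots $\lambda_1, \lambda_2$.
\end{definition}

By Freedman's theorem, $X_k$ is homeomorphic to $\Int W$.

\subsection{Symplectic blocks}
Let $B_i \to Q_i$ be the $G_i$-cover defined by $q_i$, and orient it using the boundary orientation of $Y_*$. Its boundary consists of $|G_i|$ copies of $\Sigma$. The preimage of $\lambda_i$ is a framed link $\Lambda_i$ with $|G_i|$ components. Let $DB_i \supset B_i$ denote the double.

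A {\em signing} $\epsilon$ of $B_i$ assigns $\pm 1$ to the components of $\partial B_i$, with sum zero. We write $\partial_{\epsilon} B_i$ for the boundary, with its orientation reversed on the negative components.

\begin{prop}\label{block}
There is $k \geq 1$ with the following property. For each $i \in \{1,2\}$, each signing $\epsilon$ of $B_i$ and each $n$, there is a closed connected symplectic $4$-manifold $M(i,\epsilon,n)$ such that:

$(1)$ It contains, compatibly with orientations, the union of $DB_i \times [-1,1]$ and copies of $T_{k,n}$ attached along the components of $\Lambda_i \times \{1\}$.

$(2)$ Each component of $\partial_{\epsilon} B_i \times \{0\}$ is a positively oriented symplectic surface of area $1$.

$(3)$ The complement of these surfaces contains two disjoint closed surfaces of positive self-intersection.
\end{prop}

\begin{proof}
{\bf Step 1:}
Identify the set of components of $\partial B_i$ with $G_i$ by the deck action. For both groups, every signing has the form $\epsilon = \pm \tau$ with a non-trivial character $\tau: G_i \to \{\pm 1\}$. The double cover $Q = B_i / \ker \tau$ of $Q_i$ has two boundary components $\Sigma_+$ and $\Sigma_-$, which are covered by the positive and the negative components of $\partial B_i$.

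The double $DQ$ is a union of cusped hyperbolic manifolds along their boundary tori. Each of these tori bounds a copy of the exterior of $J$, since $q_i$ is trivial there. Hence $DQ$ is irreducible, and every incompressible torus in it is isotopic to one of these. It follows that all embedded spheres and tori in $DQ$ are null-homologous.

The surface $\Sigma_+$ does not separate $DQ$ and has genus $2$, so its class has Thurston norm exactly $2$. Therefore $\Sigma_+ \cup (-\Sigma_-)$ realizes the norm of its class $2[\Sigma_+]$.

{\bf Step 2:}
By Theorem \ref{foliation}, $\Sigma_+$ and $-\Sigma_-$ are oriented leaves of a smooth taut foliation, with a closed $2$-form $\eta$ positive on the leaves. These two leaves are homologous, so we can scale $\eta$ to give both area $1$. Pull back the symplectic form and the contact structures by the covering $DB_i \to DQ$. Then $DB_i \times [-1,1]$ is symplectic with weakly convex boundary, and $(2)$ holds.

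{\bf Step 3:}
Make $\Lambda_i \times \{1\}$ Legendrian by a $C^0$-small isotopy. There are only finitely many pairs $(i,\epsilon)$. So we can fix one $k$ such that, for all of them, the given framings are at most $2k-1$ relative to the contact framings. Attach the towers by Theorem \ref{handles}.

In $DB_i \times \{-1\}$ choose two disjoint Darboux balls, and in each a Legendrian $(2,5)$ torus knot with Thurston-Bennequin number $3$. Attaching $2$-handles along them as in Theorem \ref{handles} $(1)$ produces two disjoint surfaces of self-intersection $2$. Finally, embed the result in a closed symplectic manifold.
\end{proof}

From now on we fix this $k$ and put $X = X_k$.

\section{Covering process}

\subsection{Preparation}
Let $Y$ be a graph manifold. Cut each prime summand other than $S^1 \times S^2$ into Seifert pieces, and choose one regular fiber in each piece, away from the balls used for the connected sums. We call the resulting loops $c_1, \dots, c_m \subset Y$ a {\em system of fibers}. The next lemma is a case of the computation of the Thurston norm in \cite{en}, and we include the argument.

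\begin{lemma}\label{vertical}
Let $\tilde Y \to Y$ be a finite cover. Suppose that $\zeta \in H^1(\tilde Y;\Z)$ vanishes on every component of the preimage of every $c_j$. Then the Poincar\'e dual of $\zeta$ is a sum of classes of embedded spheres and tori.
\end{lemma}

\begin{proof}
Each component of $\tilde Y$ is a connected sum of copies of $S^1 \times S^2$ and of finite covers of the other summands of $Y$. The class $\zeta$ splits accordingly, and the summands $S^1 \times S^2$ contribute spheres.

On any other summand, lift the tori and the Seifert fibrations. On each piece $\zeta$ vanishes on the fiber, so it is pulled back from the underlying surface of the base orbifold. Its dual there is the preimage of a co-oriented $1$-manifold, which is a union of annuli and tori. On each cutting torus, the two sides give homologous oriented multicurves. Such multicurves cobound a union of annuli and discs in $T^2 \times [0,1]$. Inserting these, we get a closed surface made of spheres and tori. By the Mayer-Vietoris sequence, its class differs from the dual of $\zeta$ by a combination of the cutting tori.
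\end{proof}

Call an orientation $o$ of the edges of a finite graph $\Gamma$ {\em balanced} if each vertex has as many incoming as outgoing edges. The sum of all the oriented edges is then a cycle $z_o \in H_1(\Gamma;\Z)$.

\begin{lemma}\label{euler}
If every vertex of $\Gamma$ has even valence, the cycles $z_o$ span $H_1(\Gamma;\R)$.
\end{lemma}

\begin{proof}
Let $z$ be an embedded oriented circuit. The remaining edges still have even valences, so they split into circuits, which we orient. Adding $z$ or $-z$ gives balanced orientations $o$ and $o'$ with $z_o - z_{o'} = 2z$.
\end{proof}

\subsection{Finite covers of the end}\label{covers}
Take a collar $Y_* \times [0,1] \subset W_*$, with $Y_* \times \{1\}$ in the boundary. Let $E \subset X$ be the part of $X$ that lies in this collar or in the Casson handles. It is a closed neighbourhood of an end, with boundary $Y_* = Y_* \times \{0\}$.

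Casson handles are simply connected, so $\pi_1(E)$ is the quotient of $\pi_1(Y_*)$ by the normal closure of $\lambda_1$ and $\lambda_2$. By van Kampen's theorem, $q_1$ and $q_2$ define an epimorphism
\[
q: \pi_1(E) \to \Pi = G_1 * G_2 ,
\]
whose kernel is normally generated by $\ker q_1$ and $\ker q_2$.

Let $\Pi \to G$ be a finite quotient that is injective on $G_1$ and on $G_2$, and put $d = |G|$. Let $\tilde E \to E$ be the corresponding connected cover. Its boundary $\tilde Y_*$ is connected, and consists of $d/4$ copies of $B_1$ and $d/2$ copies of $B_2$, glued along $d$ copies of $\Sigma$. Let $\Gamma$ be the dual graph. Its vertices have valence $4$ or $2$, and
\[
b_1(\Gamma) = \frac{d}{4} + 1 .
\]

There is a collapsing map $p: \tilde Y_* \to \Gamma$ that is constant on each block, away from a thin collar of its boundary. Extend it to $p: \tilde E \to \Gamma$, constant on each Casson handle. By the description of $\ker q$, any loop in $\tilde E$ that represents an element of $\ker q$ has zero image in $H_1(\Gamma;\Z)$.

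An oriented edge $e$ determines a copy $\Sigma_e$ of $\Sigma$, oriented as a boundary component of the block from which $e$ starts. For a cocycle $\xi$ on $\Gamma$, we have
\[
p^* \xi \cap [\tilde Y_*] = \sum_e \xi(e) [\Sigma_e] \ \in \ H_2(\tilde E;\Z) .
\]
Each edge occurs once in the sum, with either orientation.

\begin{prop}\label{notori}
Let $\xi \in H^1(\Gamma;\Z)$. If $p^* \xi \cap [\tilde Y_*]$ is a sum of classes of smoothly embedded spheres and tori in $\Int \tilde E$ with trivial normal bundles, then $\xi = 0$.
\end{prop}

\begin{proof}
{\bf Step 1:}
Let $\tilde E_n$ be the union of $\tilde Y_* \times [0,1]$ and the first $n$ stages of all the lifted Casson handles. By compactness, we can fix $n$ so that $\tilde E_n$ contains the spheres and tori, as well as a homology between their sum and $\sum_e \xi(e) \Sigma_e$.

Take a balanced orientation $o$ of $\Gamma$. At a vertex $v$, whose block is a copy of $B_i$, it defines a signing $\epsilon_v$ that is positive on the outgoing edges. Put $M_v = M(i,\epsilon_v,n)$. If $e$ runs from $v$ to $v'$, then $\Sigma_e$ is a positively oriented symplectic surface of area $1$ in both $M_v$ and $M_{v'}$.

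{\bf Step 2:}
In each of these two manifolds, a tubular neighbourhood of $\Sigma_e$ has coordinates $(y,x,t)$. Here $y \in \Sigma_e$, $x$ is a normal coordinate in the double that is positive on the block, and $t$ is the coordinate of $[-1,1]$. The two blocks induce opposite boundary orientations on $\Sigma_e$. Hence the map that is the identity in these coordinates reverses the orientation of the $4$-manifolds. It preserves the symplectic orientation of $\Sigma_e$, so it reverses that of the normal bundles.

Form the fiber sum by these maps, along all the edges. That is, remove the sets $\{x^2+t^2 < r^2\}$ for a small $r$ and identify their boundaries. By Theorem \ref{sum} we obtain a closed connected symplectic manifold $M_o$. By Proposition \ref{block} $(3)$, $b^+(M_o) \geq 2$.

The blocks at level $t=0$ join to form a copy of $\tilde Y_*$ in $M_o$, and their sides $t>0$ match. Take a thin collar on this side, add tubular neighbourhoods of the cylinders $\Lambda_i \times [0,1]$ in each $M_v$, and add the towers attached to them. This gives a smooth embedding $\tilde E_n \subset M_o$.

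{\bf Step 3:}
In $M_o$, the surface $\Sigma_e \subset \tilde Y_*$ is isotopic to a parallel copy $\{x = x_0, \ t=0\}$ in $M_v$. This copy is symplectic if we choose $x_0>0$ small and perform the sum in a still smaller neighbourhood. It has genus $2$ and trivial normal bundle, so $\langle c_1(M_o), \Sigma_e \rangle = -2$ when $e$ is oriented by $o$. Theorem \ref{adj} now gives
\[
0 = \Big\langle c_1(M_o), \sum_e \xi(e) [\Sigma_e] \Big\rangle = -2 \, \xi(z_o) .
\]
This holds for every balanced orientation $o$, so $\xi=0$ by Lemma \ref{euler}.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{general}}
We know from subsection \ref{structure} that $X$ is homeomorphic to $\Int W$. Suppose that $X$ has a complete metric with $(**)$.

\vspace{1mm}
{\bf Step 1:}
By Theorem \ref{exhaust}, there is a compact smooth domain $\Omega$ that contains $Y_*$ in its interior and is bounded by a graph manifold. Put $Y = \partial \Omega \cap E$. This is a graph manifold in $\Int E$, and $\Omega \cap E$ is a compact cobordism from $Y_*$ to $Y$. Let $c_1, \dots, c_m$ be a system of fibers of $Y$. Each defines an element $q(c_j) \in \Pi$ up to conjugacy.

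\vspace{1mm}
{\bf Step 2:}
The group $\Pi$ is virtually free, hence residually finite. Choose a finite quotient $G$ that is injective on $G_1$ and $G_2$, and in which each $q(c_j)$ of infinite order has order at least $4m$. We use the notation of subsection \ref{covers} for this quotient.

If $q(c_j)$ has finite order, it is conjugate into $G_1$ or $G_2$, so it has the same order in $G$. Each component of the preimage of $c_j$ then represents an element of $\ker q$, and has zero image in $H_1(\Gamma;\Z)$.

If $q(c_j)$ has infinite order, the preimage of $c_j$ has at most $d/(4m)$ components. In total there are at most $d/4$ components of this second kind.

Since $b_1(\Gamma) = d/4+1$, there is a class $0 \ne \xi \in H^1(\Gamma;\Z)$ such that $p^*\xi$ vanishes on every component of the preimage of every $c_j$.

\vspace{1mm}
{\bf Step 3:}
The preimage $\tilde Y \subset \tilde E$ of $Y$ is homologous to $\tilde Y_*$, so
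\[
p^* \xi \cap [\tilde Y_*] = p^* \xi \cap [\tilde Y] .
\]
By Lemma \ref{vertical}, the right-hand side is a sum of classes of spheres and tori embedded in $\tilde Y$. They are two-sided in a two-sided hypersurface, so their normal bundles in $\tilde E$ are trivial. Proposition \ref{notori} gives $\xi=0$, a contradiction. This proves Theorem \ref{general}.

Theorem \ref{main} follows from the case $W = V \natural V \natural V$, together with Lemma \ref{standard}. \qed

\section{$L^2$ harmonic forms}
We prove Theorem \ref{l2}. The idea is that harmonicity and the $L^2$ norm of a $2$-form are conformally invariant in dimension four, while the $L^2$ norm of its primitive is not.

\begin{proof}[Proof of Theorem \ref{l2}]
{\bf Step 1:}
Let $U \subset X$ be an open topological collar of the end, homeomorphic to $\partial W \times \R$. Choose an exhaustion by compact smooth domains $K_1 \Subset K_2 \Subset \cdots$ with $X \setminus U \subset \Int K_1$, and put $A_i = K_{i+1} \setminus \Int K_i$. After passing to a subsequence, each $\Int A_i$ contains a shell $U_i = \partial W \times (s_i,s_i')$ that separates $K_i$ from $X \setminus K_{i+1}$. Note that $H^2(U;\R)=0$ and $H^1(U_i;\R)=0$.

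In $U_i$ choose a closed smooth hypersurface that also separates these two sets, and a compact tubular neighbourhood $N_i \subset U_i$ of it. Fix a metric on $X$ that is a product near each $\partial K_i$, and a product of length $1$ on each $N_i$.

Hodge theory, on $\partial K_i$ and on the compact manifold with boundary $A_i$, gives constants $c_i$ and $C_i$ with the following properties.
\begin{itemize}
\item Every $1$-form $\alpha$ on $\partial K_i$ satisfies $| \int \alpha \wedge d\alpha | \leq c_i ||d \alpha||^2_{L^2}$.
\item Every smooth exact $2$-form $u$ on $A_i$ has a smooth primitive whose $L^2$ norm is at most $C_i ||u||_{L^2}$.
\end{itemize}
Choose $T_i$ so large that
\[
\sum_i C_i^2 \Big( \frac{c_i}{T_i} + \frac{c_{i+1}}{T_{i+1}} \Big) < \infty .
\]
Insert a cylinder $\partial K_i \times [0,T_i]$ along each $\partial K_i$. This gives a complete metric $g_0$ on $X$, in which the pieces $A_i$ keep their metrics.

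{\bf Step 2:}
Since $b^+(W)>0$, there is a closed form $v \in \Omega^2_c(X)$ with $\int_X v \wedge v>0$. Let $v'$ be its projection to the $L^2$ orthogonal complement of $d \Omega^1_c(X)$. Then $v'$ is closed and co-closed. It is an $L^2$ limit of forms $v - da$ with $a$ compactly supported, so $\int_X v' \wedge v' = \int_X v \wedge v>0$. Hence the self-dual part of $v'$ is a non-zero $L^2$ harmonic form. Let $u$ be its multiple of norm $1$, and write $u = d\alpha$ on $U$.

The $i$-th cylinder has a slice over which $\int |u|^2 \leq 1/T_i$. Since $u$ is self-dual, $|u|^2 \vol = d(\alpha \wedge u)$. Stokes' theorem between two consecutive such slices gives
\[
||u||^2_{L^2(A_i)} \leq \frac{c_i}{T_i} + \frac{c_{i+1}}{T_{i+1}} .
\]
So there are primitives $\alpha_i$ of $u$ on $A_i$ with $\sum_i ||\alpha_i||^2_{L^2(A_i)} < \infty$.

{\bf Step 3:}
On $U_i$ we have $\alpha - \alpha_i = df_i$ for some function $f_i$. Take $\chi_i \in C_c^{\infty}(U_i)$ equal to $1$ near $N_i$, and replace $\alpha$ by $\alpha - \sum_i d(\chi_i f_i)$. The new primitive is square integrable on an open neighbourhood of the closed set $N = \bigcup_i N_i$. Hence there is a smooth function $f: X \to (0,1]$, equal to $1$ on $N$, with
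\[
\int_{X \setminus K_1} f^2 |\alpha|^2 \vol_{g_0} < \infty .
\]
Put $g = f^2 g_0$. Every divergent path crosses infinitely many $N_i$, so $g$ is complete. The form $u$ is self-dual, harmonic and in $L^2$ for $g$ as well. The last integral is the square of the $L^2$ norm of $\alpha$ for $g$. Thus $0 \ne u \in \mathcal H^+_e(X,g)$.
\end{proof}

\section{{\bf Appendix:} Second variation of the weighted area}
The following computation is standard; compare \cite[Section 3]{cl}. We include it to fix the constants.

\begin{lemma}\label{second}
Let $w = e^{\phi}$ and $h$ be smooth. Suppose that a compact smooth domain $\Omega$ minimizes $\int_{\partial \Omega} w + \int_{\Omega} hw$ under small deformations. Then on $Y = \partial \Omega$, every $\zeta \in C^{\infty}(Y)$ satisfies
\[
\int_Y \big( \kappa - 2 \Delta \phi - |\nabla \phi|^2 + h^2 - 2 |\nabla h| \big) \zeta^2 \ \leq \ \int_Y 4 |\nabla \zeta|^2 + \kappa_Y \zeta^2 .
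\]
\end{lemma}

\begin{proof}
Let $\nu$ be the outward unit normal, $A$ the second fundamental form, and $H = \Div_Y \nu$. The first variation gives $H + \partial_{\nu} \phi = -h$. The second variation with normal speed $\psi$ gives
\[
0 \leq \int_Y w \Big( |\nabla \psi|^2 + \big( - |A|^2 - \Ric(\nu,\nu) + \nabla^2 \phi(\nu,\nu) + \partial_{\nu} h \big) \psi^2 \Big) .
\]
Multiply by $2$ and substitute the identities
\begin{align*}
2|A|^2 + 2 \Ric(\nu,\nu) & = \kappa - \kappa_Y + |A|^2 + H^2, \\
\nabla^2 \phi(\nu,\nu) & = \Delta \phi - \Delta_Y \phi - H \partial_{\nu} \phi, \\
H^2 + 2 H \partial_{\nu} \phi & = h^2 - |\nabla \phi|^2 + |\nabla^Y \phi|^2 .
\end{align*}
Drop $|A|^2$ and put $\psi = w^{-1/2} \zeta$. The left-hand side of the lemma is then at most
\[
\int_Y \kappa_Y \zeta^2 + 2 \big| \nabla \zeta - \tfrac12 \zeta \nabla^Y \phi \big|^2 - \big( 2 \Delta_Y \phi + |\nabla^Y \phi|^2 \big) \zeta^2 .
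\]
After an integration by parts, this equals
\[
\int_Y \kappa_Y \zeta^2 + 4 |\nabla \zeta|^2 - 2 \big| \nabla \zeta - \tfrac12 \zeta \nabla^Y \phi \big|^2 . \qedhere
\]
\end{proof}

\end{document}
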